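# Bounded Knapsack in the Time of One Min-Plus Convolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic reduction from bounded Knapsack, with $N$ records and maximum weight $W$, to min-plus convolution. If convolution of length $n$ takes time $\widetilde O(n^\rho)$ for a fixed $\rho>1$, then Knapsack takes time $\widetilde O(N+W^\rho)$. The best previous bound was $\widetilde O(N+W^{\max\{\rho,3/2\}+\varepsilon})$. Our algorithm computes the optima for a whole window of $2W+1$ consecutive total weights. For that task the reduction is optimal up to logarithmic factors. The result extends to integer programs with any fixed number of equations.

## 1. Introduction

A bounded Knapsack instance has a capacity and $N$ records, each with a weight at most $W$, a profit, and a binary-encoded multiplicity. All input numbers are integers. Let $G\ge2$ bound the bit length of $N$ and of every input number. The notation $\widetilde O$ hides factors polynomial in $G$.

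**Previous results.** Bringmann [Bri24] and, for 0-1 Knapsack, Jin [Jin24] obtained time $\widetilde O(N+W^2)$. Vaughn [Vau26] gave a simpler algorithm using $O(N+W^2\log^3(W+2))$ arithmetic operations. Alman and Vassilevska Williams [AV26] then showed that min-plus convolution is truly subquadratic. Given a convolution algorithm with time $\widetilde O(n^\rho)$, the following bounds are known for every fixed $\varepsilon>0$.

- Zhou [Zho26] obtains randomized time $\widetilde O(N+W^{4(3-\rho)/(8-3\rho)+\varepsilon})$ for polynomially bounded inputs.
- Chen, Mao and Zhang [CMZ26c] obtain $\widetilde O(N+W^{\max\{\rho,3/2\}+\varepsilon})$, the best previous bound. For bounded integer programs with $e$ equations they obtain $\widetilde O(N+W^{(\max\{\rho,3/2\}+\varepsilon)e})$, plus one linear program.

**Our result.** We remove both the $\varepsilon$ and the floor of $3/2$. Consider
$$\min\{\hat c\cdot x:\ Ax=y,\ 0\le x\le u,\ x\in\mathbb Z^N\},\qquad A\in\{-W,\dots,W\}^{e\times N}.$$
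Given $t\in\mathbb Z^e$, the *window problem* asks for the optimal value for every integer $y\in t+[-W,W]^e$, and for an optimal solution for any one requested $y$.

**Theorem 1.** Fix $e\ge1$ and $1<\rho\le2$. A deterministic algorithm solves the window problem in time $\widetilde O(N+W^{e\rho})$, plus calls to min-plus convolution. The calls have $O(G)$-bit entries and lengths $\ell_1,\ell_2,\ldots\le W^e$ with $\sum_i \ell_i^\rho=\widetilde O(W^{e\rho})$.

**Corollary 2.** Suppose min-plus convolution of length $n$ with $b$-bit entries takes time $T(n)\operatorname{poly}(b)$, where $T(n)/n^\rho$ is nondecreasing for some fixed $\rho>1$. Then the window problem takes time $\widetilde O(N+T(W^e))$, and bounded Knapsack takes time
$$\widetilde O\bigl(N+T(W)\bigr).$$
The Knapsack bound also holds with the maximum profit in place of $W$.

*Proof.* We have $T(\ell_i)\le T(W^e)(\ell_i/W^e)^\rho$ and $W^{e\rho}=O(T(W^e))$. For Knapsack, negate the profits and add a slack record of weight $1$ and cost $0$. For small profits, discard nonpositive profits and binary search for the optimum $V$. Each test minimizes weight subject to "profit minus surplus equals $V$". If the convolution algorithm has bounded error, repeat each call $O(G)$ times and take the majority. ∎

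For example, the randomized convolution algorithm of [Zho26, Lemma 3.6] gives Knapsack time $\widetilde O(N+W^{\rho_0})$ with $\rho_0=1.9601397040925$. We do not improve the convolution exponent itself. At present exponents, our gain over [CMZ26c] is that $W^\varepsilon$ becomes a polylogarithm, whose degree depends on $\rho$. The gain is polynomial for $\rho<3/2$.

**Optimality.** Let $f,g$ be arrays indexed by $0,\dots,n-1$. Create items of weight $4n+i$ and cost $f_i$, and items of weight $6n+i$ and cost $g_i$. For $0\le k\le 2n-2$, a subset of weight $10n+k$ consists of exactly one item of each kind. One window instance with $W<7n$ therefore computes the convolution. So for $e=1$ and every $\rho>1$, the window problem has an $\widetilde O(N+W^\rho)$ algorithm if and only if convolution has an $\widetilde O(n^\rho)$ algorithm.

**Method and credit.** A subproblem is a pool of vectors in a box with $\Psi$ lattice points. For each box-sized cell of targets we find linear programming prices. Every optimal solution agrees with the solution these prices induce, except on $R^{O(1)}$ arbitrary items and on a pool of cheap items. The cheap pool has lower rank or fits in a box with about $\Psi/R$ points, and we recurse on it. A packing argument shows that the total number of targets hardly grows. Inserting the exceptional items costs $R^{O(1)}\Psi^{\rho-1}$ per target.

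Covering by caps was introduced to this area by Jin and Mao [JM26] and by Chen, Mao and Zhang [CMZ26a]. Recursion through sublattices and appended coordinates, with a volume potential, comes from [CMZ26a, CMZ26b, Zho26]. Three changes give our bound.

1. Our structural step (Lemma 7) works for polylogarithmic $R$. It uses dissociated sets and lattice transference, and needs no inverse theorem for subset sums.
2. We let $R$ grow with the progress already made. The shrinking factor $\Psi^{\rho-1}$ then pays for all overheads, including those of growing dimension.
3. We compute prices once per cell of $\Psi$ targets. This avoids the tables of LP values that cause the exponent $3/2$ in [CMZ26c].

The proof of Theorem 1 uses no result of these papers.

## 2. Standard tools

"Symmetric" means symmetric about the origin, and $\#K$ is the number of integer points in $K$. For item data $a_i$, write $a(S)=\sum_{i\in S}a_i$ and $a(p)=\sum_ip_ia_i$. We identify sets with their indicator vectors.

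**(F1) Counting.** If $K\subset\mathbb R^d$ is bounded, convex and symmetric, and $s\ge1$, then any translate of $sK$ has at most $(4s+1)^d\,\#K$ integer points. Indeed, $(4s+1)^d$ translates of $K/2$ cover it.

**(F2) Ellipsoid method** [GLS88, Ch. 6]. For rational polytopes with a known bound on the bit length of their vertices or facets, exact separation and exact linear optimization are equivalent in oracle-polynomial time. An optimal vertex can be returned. Hence such oracles are preserved by a constant number of intersections, Minkowski sums and linear images.

**(F3) Spanners** [AK08]. Let a compact set $K$ span $\mathbb R^h$. With $\operatorname{poly}(h)$ linear optimizations over $K$, one finds $h$ of the returned points such that every point of $K$ is a linear combination of them with coefficients in $[-2,2]$.

**(F4) Transference** ([Ban93] with John's theorem). Let $\Lambda$ be a full-rank lattice and $K$ a symmetric convex body in an $h$-dimensional space. Suppose every nonzero linear functional that is integral on $\Lambda$ has maximum greater than $s$ on $K$. Then $(h^2/s)K$ contains $h$ linearly independent vectors of $\Lambda$.

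**(F5) Rounding.** Given $v_i\in\mathbb R^h$, costs $r_i\ge0$ and $q\in[0,1]^J$, there is $T\subseteq J$ such that $r(T)\le r(q)$ and $v(q)-v(T)$ is a $[0,1]$-combination of at most $h$ of the $v_i$. To see this, round down a cheapest basic solution with sum $v(q)$.

**(F6) Residues.** In an abelian group of order at most $R$, every finite family has a subfamily of fewer than $R$ members with the same sum. Indeed, any $R$ members contain a nonempty zero-sum subfamily.

A set of vectors is *dissociated* if its subset sums are distinct. If $D$ is a maximal dissociated subset of a family, then every member of the family is a $\{0,\pm1\}$-combination of $D$.

**Lemma 3 (boxes).** Let integer vectors $a_i$ generate a lattice of rank $d$, and put $P=\operatorname{conv}\{\pm a_i\}$. One can find a basis of this lattice in whose coordinates
$$P\subseteq Q\subseteq 2^{O(d^2)}P,\qquad Q=\prod_{k=1}^d[-n_k,n_k],$$
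for positive integers $n_k$. The time per vector is polynomial in the dimension and bit length.

*Proof.* Compute the lattice by updating a Hermite normal form one vector at a time. Take a spanner of $\{\pm a_i\}$ and declare it orthonormal. Then $P$ lies between the balls of radii $d^{-1/2}$ and $2\sqrt d$. An LLL-reduced basis $f_1,\dots,f_d$ satisfies $\prod_k\|f_k\|\le2^{d^2}|\det(f_1,\dots,f_d)|$ [LLL82]. Let $n_k$ be the largest absolute $k$-th coordinate of any $a_i$. Cramer's rule gives $n_k\|f_k\|\le 2^{d^2+1}\sqrt d$, which proves the claim. ∎

In particular, $\#Q$ agrees within a factor $2^{\operatorname{poly}(d)}$ with the *normalized volume* of $P$, its volume divided by the determinant of the lattice.

## 3. The recursive problem

### Items

Settle zero columns by the signs of their costs. Regard every other record as a collection of 0-1 *items*, one per copy. Number the items $1,2,\dots$, sorted by column and then by *true cost* $\hat c_i$. There are at most $2^{2G}$ items, and we never list them.

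For a parameter $\nu=O(G)$ fixed below, perturb the costs to
$$\tilde c_i=\hat c_i+\sum_{k=1}^{\nu}\delta^k\bigl(i^k-(i-1)^k\bigr),$$
where $\delta=2^{-\Theta(\nu G)}$ is sufficiently small. The perturbations are nonnegative and total less than $1$. Hence an optimum for $\tilde c$ is an optimum for $\hat c$. We also have the following property.

**(P)** If $y\ne0$ is an integer vector with at most $\nu$ nonzero entries, each at most $2^\nu$ in absolute value, then $\sum_iy_i\tilde c_i\neq0$.

Indeed, this sum is a polynomial in $\delta$ with integer coefficients of size $2^{O(\nu G)}$. It is a nonzero polynomial because the functions $i^k-(i-1)^k$ span all polynomials in $i$ of degree below $\nu$. So our $\delta$ is not a root.

Along one column, $\tilde c_i$ strictly increases. After $\widetilde O(N)$ preprocessing, sums of $\hat c$ or $\tilde c$ over an interval of items take time $\operatorname{poly}(G)$, since the perturbation telescopes.

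To *flip* a set $g$ of items is to negate their vectors and costs. A solution $S$ then corresponds to $S\triangle g$, and sums and costs shift by constants.

### Nodes

A node of the recursion has the following data.

- A pool $I$ of possibly flipped items, with nonzero vectors $a_i$ that generate $\mathbb Z^d$.
- A box $Q$ as in Lemma 3. We put $\Psi=\#Q$.
- A linear map $w:\mathbb Z^d\to\mathbb Z^e$ sending $a_i$ to the signed original column.
- *Working costs* $c_i\in[0,1]$. They equal a common positive multiple of the signed costs $\tilde c_i$, plus a linear function of $a_i$.
- A window, with center $t\in\mathbb Z^e$ and radius $L\ge W$.

A set $S\subseteq I$ is *optimal* if it minimizes $c$ among subsets of $I$ with sum $a(S)$. It is *relevant* if it is optimal, $c(S)\le1$, and $\|w(a(S))-t\|_\infty\le L$.

The node must return a sparse table indexed by $\mathbb Z^d$ with two properties:

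- Every entry at $y$ is the true cost of some subset of $I$ with sum $y$.
- For every relevant $S$, there is an entry at $a(S)$ of value at most $\hat c(S)$.

A node with an empty pool has $d=0$ and returns the single entry $0$.

For the root, flip the items with $\tilde c_i<0$, shift $t$ accordingly, and scale the perturbed costs to total at most $1$. Apply Lemma 3 and set $L=W$. Here $w$ is injective and every optimal set in the window is relevant. So the root table gives all values in the window problem.

Define
$$B=\Bigl\{a(y):y\in[-1,1]^I,\ \sum_i c_i|y_i|\le1\Bigr\},\qquad K[L']=\{u\in K:\|w(u)\|_\infty\le L'\}.$$
We measure the size of a node by $\#B[L']$. Note that $B$ contains every $\pm a_i$.

### Parameters

Every node has a *level* $j$, and the root has level $0$. Put
$$\eta=\frac{\rho-1}{33+8e},\qquad R_j=G^{C_0(1+\eta)^j},$$
for a constant $C_0\ge1$. A node of level $j$ uses an integer $R\in[R_j,2R_j]$ and the number $\kappa=18d(d+1)$. Marking a child's data by a star, every child will be of one of two kinds.

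- **Rank drop:** $d^*<d$ and $\Psi^*\le2^{\operatorname{poly}(d)}\Psi$. The level stays $j$.
- **Shrink:** $d^*\le d+1$ and $\Psi^*\le2^{\operatorname{poly}(d)}\Psi/R$. The level becomes $j+1$.

The polynomials here are absolute. Consequently, a node of level $j$ has depth at most $2j+e$, rank $d\le j+e$, and
$$1\le\Psi\le \frac{2^{\operatorname{poly}(j)}\,W^e}{\prod_{i<j}R_i}=2^{\operatorname{poly}(j)}\,W^e\,(R_0/R_j)^{1/\eta}.\tag{1}$$

It follows that $j,d=O(\log G)$ and $\log\Psi=O(G)$, with constants independent of $C_0$. A dissociated set of $m$ integer vectors in $Q$ satisfies $2^m\le m^d\Psi$, so $m=O(G)$.

Choose $\nu=O(G)$ to bound $\kappa$, $\log_2(d!\,\Psi)$ and all such $m$ whenever these bounds hold. Then choose $C_0$ so that $R_0\ge\nu^{10}$. At a nonempty node we thus have
$$36\le\kappa\le\nu,\qquad R\ge\nu^{10},\qquad \log R=O(G).$$

At level $j$, write $X\lesssim Y$ for $X\le G^{\operatorname{poly}(j)}Y$, where the polynomial depends only on $e$ and $\rho$. This absorbs $\operatorname{poly}(G)$, $2^{\operatorname{poly}(d)}$ and $\nu^d$. Powers of $R$ are always displayed.

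### Representation

A pool is stored as *runs*. A run is an interval of items with the same original column, sign and vector. Each step of the recursion splits a run into at most two runs. At most $\Psi$ original columns are present, since they lie in $w(Q\cap\mathbb Z^d)$. So there are $\lesssim\Psi$ runs.

The working costs have a common denominator and bit length $\lesssim1$, as we check in Section 6. Along a run they are an affine function of $\tilde c_i$, so they are strictly monotone.

We can therefore optimize a linear function over the zonotope $\{(a(p),c(p)):p\in[0,1]^I\}$ by one binary search per run. The same holds if the $a_i$ are replaced by other vectors that are constant on runs. By (F2), each linear program over such a zonotope below takes time $\lesssim\Psi$.

A *cell* is a box $x+Q$ with $x\in\prod_k2n_k\mathbb Z$. The cells tile $\mathbb R^d$. Each contains $\Psi$ integer points, and each point lies in at most $2^d$ cells. Also $\|w\|_\infty\le2^{\operatorname{poly}(d)}W$ on $Q$. Hence (F1) gives the following bound.

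**(C)** If $K$ is bounded, convex and symmetric, $Q\subseteq2^{\operatorname{poly}(d)}K$, and $L'\ge W$, then any translate of $2^{\operatorname{poly}(d)}\cdot K[L']$ meets $\lesssim\#K[L']/\Psi$ cells.

The cells meeting a polytope are connected under adjacency. We list them by graph search, with at most $3^d$ feasibility tests per cell.

## 4. Caps

Fix a nonempty node. For the geometry only, add $2d$ *dummy* items of cost $0$, whose vectors are $\pm2n_k$ times the $k$-th unit vector. Their fractional sums form $2Q$. Call the enlarged pool $I^+$.

For a price vector $\lambda\in\mathbb R^d$, let $\bar c_i=c_i-\lambda\cdot a_i$. The *anchor* of $\lambda$ is $g=\{i:\bar c_i<0\}$. For $p\in[0,1]^{I^+}$ put
$$\beta_\lambda(p)=\sum_i|\bar c_i|\,|p_i-g_i|=c(p)-\lambda\cdot a(p)-\sum_i\min\{0,\bar c_i\},$$
and let $C_\lambda(\Delta)=\{a(p):\beta_\lambda(p)\le\Delta\}$. For $S\subseteq I$, define $\beta_\lambda(S)$ by setting the dummies as in $g$. Note that $\beta_0=c$.

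A *cap at $x$ of height $\Delta$* is a triple $(\lambda,\Delta,M)$, with $M$ a symmetric polytope, such that
$$x+M\subseteq C_\lambda(\Delta)\subseteq x+\kappa M.$$
For $s\ge1$ and $y\in[-1,1]^{I^+}$, a cap satisfies
$$\sum_i|\bar c_i||y_i|\le s\Delta\ \Longrightarrow\ a(y)\in2s\kappa M.\tag{2}$$
This holds because $y/s$ is a difference of two points with $\beta_\lambda\le\Delta$. Taking $y=p-g$ gives
$$C_\lambda(s\Delta)\subseteq x+3s\kappa M.\tag{3}$$

**Lemma 4 (existence).** Let $x$ be an interior point of $\{a(p):p\in[0,1]^{I^+}\}$ and let $\Delta>0$, both of bit length $\lesssim 1$. A cap at $x$ of height $\Delta$ can be computed in time $\lesssim\Psi$.

*Proof.* Let $\psi(x)=\min\{c(p):a(p)=x\}$, and define the duality gap
$$\gamma(\mu)=\psi(x)-\mu\cdot x-\sum_i\min\{0,c_i-\mu\cdot a_i\}.$$
By LP duality, the convex function $\gamma$ attains its minimum $0$ at some $\mu_0$. Duality also gives, for all $\lambda$ and $u$,
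$$\min\{\beta_\lambda(p):a(p)=x+u\}=\gamma(\lambda)+\sup_\mu\bigl((\mu-\lambda)\cdot u-\gamma(\mu)\bigr).\tag{4}$$

The polyhedron $\Pi=\{\mu:\gamma(\mu)\le\Delta/2\}$ is full-dimensional, and it is bounded because $x$ is interior. Evaluating $\gamma$ and a subgradient gives a separation oracle. Find a vertex $v_0$ and, by (F3), vertices $v_1,\dots,v_d$ such that the $v_k-v_0$ form a spanner of $\Pi-v_0$. Let $\lambda$ be the average of $v_0,\dots,v_d$, and put
$$\Omega=\Bigl\{\sum_ks_k(v_k-v_0):|s_k|\le\tfrac1{d(d+1)}\Bigr\},\qquad\kappa_0=3d(d+1).$$
Then $\lambda+\Omega\subseteq\Pi\subseteq\lambda+\kappa_0\Omega$. Define
$$M=\{u:\omega\cdot u\le\Delta/(4\kappa_0)\text{ for all }\omega\in\Omega\}.$$

For any $\mu$, put $s=\max\{1,2\gamma(\mu)/\Delta\}$. Convexity gives $\mu_0+(\mu-\mu_0)/s\in\Pi$, so $\mu-\lambda\in2s\kappa_0\Omega$. For $u\in M$ we get $(\mu-\lambda)\cdot u\le\max\{\Delta/2,\gamma(\mu)\}$. Thus (4) is at most $\Delta$, and $x+M\subseteq C_\lambda(\Delta)$.

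Conversely, suppose (4) is at most $\Delta$. Taking $\mu\in\lambda+\Omega$ shows $\omega\cdot u\le3\Delta/2$ for all $\omega\in\Omega$. So $u\in6\kappa_0M=\kappa M$. ∎

A cap **$s$-captures** a set $S\subseteq I$ if some $S^\circ\subseteq I$ satisfies
$$\beta_\lambda(S^\circ)\le s\Delta,\qquad |S\triangle S^\circ|<R,\qquad (1+|S\triangle S^\circ|)\,Q\subseteq sM.$$

The next lemma is a version of the engulfing property of sections of convex functions; see [Gut01].

**Lemma 5 (engulfing).** Let $(\lambda,\Delta,M)$ be a cap at $x$. Suppose $C_{\lambda'}(\Delta')$ meets $x+M/2$, and $\Delta\le2\Delta'$. Then for $s\ge1$,
$$\beta_\lambda(p)\le s\Delta\ \Longrightarrow\ \beta_{\lambda'}(p)\le\kappa^2s\Delta'.$$
If moreover $(\lambda',\Delta',M')$ is a cap, then $M\subseteq\kappa^4M'$, and the second cap $\kappa^4s$-captures every set that the first $s$-captures.

*Proof.* We have $\beta_{\lambda'}(p)-\beta_\lambda(p)=f(a(p))$ for an affine function $f$. Let $z$ be the common point. Then $f(z)\le\Delta'$, and $f\ge-\Delta$ on $z+M/2\subseteq C_\lambda(\Delta)$. So the linear part of $f$ is at most $6\Delta'$ in absolute value on $M$.

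If $\beta_\lambda(p)\le s\Delta$, then $a(p)-z\in4s\kappa M$ by (3). Hence
$$\beta_{\lambda'}(p)\le(2s+1+24s\kappa)\Delta'\le\kappa^2s\Delta'.$$

If the second triple is a cap at $x'$, then $x+M\subseteq C_{\lambda'}(\kappa^2\Delta')\subseteq x'+3\kappa^3M'$. By symmetry, $M\subseteq\kappa^4M'$. The claim about capturing follows with the same $S^\circ$. ∎

**Lemma 6 (height one).** A cap at $x$ of height $1$ $\kappa^2$-captures every relevant $S$ with $a(S)\in x+Q$.

*Proof.* Write $\beta_\lambda(p)=c(p)+f(a(p))$ with $f$ affine. Since $x\in C_\lambda(1)$ and $c\ge0$, we have $f(x)\le1$.

Let $u\in Q$. Replacing $u$ by $-u$ if needed, assume $f(x+u)\le1$. Extend $S$ by fractional dummies to a point $p$ with $a(p)=x+u$. Then $\beta_\lambda(S)\le\beta_\lambda(p)\le2$, and (3) gives $u\in6\kappa M$. So we may take $S^\circ=S$. ∎

## 5. A cap captures the optima or yields a smaller pool

Fix a cap $(\lambda,\Delta,M)$ at $x$, with anchor $g$. Flip $g\cap I$ and translate $x$ accordingly. In this section $a_i$ and $x$ denote the flipped data.

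Put $r_i=|\bar c_i|/\Delta$. The optimal sets now minimize $r$ among sets with the same sum. With $C=\{a(q):q\in[0,1]^I,\ r(q)\le1\}$, removing the dummies gives
$$x+M\subseteq C+2Q,\qquad C\subseteq x+\kappa M+2Q.\tag{5}$$

Put $H=R^7$, and call an item *cheap* if $r_i\le1/H$. From the cheap items remove maximal dissociated sets $D_1,\dots,D_H$, one after another. Within a run, always remove the costliest remaining cheap item. Let $J$ be the set of cheap items left. Both $J$ and $I\setminus J$ meet each flipped run in an interval.

Each $D_h$ is found greedily in time $\lesssim\Psi$, by scanning the runs while maintaining the table of its $\{0,\pm1\}$-combinations inside $\nu Q$.

**Lemma 7 (dichotomy).** In time $\lesssim H\Psi$ one can do one of the following.

**(A)** Correctly report that the cap $4$-captures every optimal set with sum in $x+Q$.

**(B)** Produce a child pool that is a rank drop or a shrink. Its items are $J$ and its working costs are $r_i/\kappa^{10}$. Before normalization by Lemma 3, its vectors are the $a_i$, possibly with one integer coordinate appended, and its map $w$ ignores that coordinate. It satisfies $\#B^*[L']\lesssim\#M[L']$ for every $L'$.

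If $J$ is empty, the outcome is (B).

*Proof.*

**Step 1: sublattices and thin pools.** Let $P_J=\operatorname{conv}\{\pm a_i:i\in J\}\subseteq Q$. If $J$ does not span $\mathbb R^d$, output $J$. This is a rank drop, by Lemma 3 and (F1).

Otherwise let $b_1,\dots,b_m$ be a maximal dissociated set of vectors of $J$. Define $\pi:\mathbb R^m\to\mathbb R^d$ by $\pi(z)=\sum_kz_kb_k$. For $i\in J$ choose $\phi_i\in\{0,\pm1\}^m$ with $\pi(\phi_i)=a_i$. Let $\phi_i$ depend only on $a_i$, and let it be the $k$-th unit vector when $a_i=b_k$. The lattice generated by $J$ is $\Gamma=\pi(\mathbb Z^m)$. Test whether
$$[\mathbb Z^d:\Gamma]\le R\qquad\text{and}\qquad Q\subseteq R\,\pi([-1,1]^m).\tag{6}$$

If either test fails, output $J$. We check that this is a shrink.

- If the first test fails, the normalized volume of $P_J$ is at most $\operatorname{vol}(Q)/R$.
- If the second fails, some $u\in Q$ lies outside $RP_J$. The translates $P_J+(2k/R)u$ for integers $0\le k\le R/2$ are disjoint and lie in $2Q$. So $\operatorname{vol}(P_J)\le2^{d+1}\operatorname{vol}(Q)/R$.

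From now on assume (6).

**Step 2: searching for a new coordinate.** Define the symmetric polytope
$$K=\Bigl\{\phi(y):y\in[-1,1]^J,\ \sum_ir_i|y_i|\le1\Bigr\}+[-R^2,R^2]^m.$$
The first summand is obtained from the zonotope generated by the vectors $(\pm\phi_i,r_i)$ by intersecting with a halfspace and projecting. So we can optimize over $K\cap\ker\pi$ in time $\lesssim\Psi$.

For $\xi\in\mathbb Z^m$, let $\|\xi\|_*$ be the maximum of $\xi\cdot z$ over $z\in K\cap\ker\pi$. By Hahn–Banach there is $\theta\in\mathbb R^d$ with
$$|\xi\cdot z-\theta\cdot\pi(z)|\le\|\xi\|_*\qquad\text{for all }z\in K.\tag{7}$$

Suppose some $\xi$ has $0<\|\xi\|_*\le\nu^5$. Subtracting $\lfloor\theta\rfloor\cdot\pi$ from the functional $\xi$ does not change it on $\ker\pi$, so we may assume $\theta\in[0,1)^d$. By (7), $|\xi_k-\theta\cdot b_k|\le\nu^5/R^2<1/4$.

Round each coordinate $\theta_l$ down to a multiple of $1/(4dn_l)$, obtaining $\theta'$. Then $\xi_k$ is the integer nearest to $\theta'\cdot b_k$. There are at most $(2d)^d\Psi$ choices of $\theta'$, so we can list candidates that include $\xi$.

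Compute one spanner of $K\cap\ker\pi$. For each candidate, take its largest absolute value on the spanner. This estimate lies between $\|\xi\|_*/(2m)$ and $\|\xi\|_*$, and it takes time $\lesssim1$. Accept a candidate whose estimate is in $(0,\nu^5]$. If $\ker\pi=\{0\}$, accept none.

Suppose we accept $\xi$, so that $0<\|\xi\|_*\le\nu^7$. Output $J$ with the vectors $(a_i,\xi\cdot\phi_i)$. These integer vectors span $\mathbb R^{d+1}$, because the $\phi_i$ span $\mathbb R^m$ and $\xi$ is nonzero on $\ker\pi$. Since $R^2\phi_i\in K$, inequality (7) places them in
$$\{(u,s):u\in Q,\ |s-\theta\cdot u|\le1/R\}.$$
This body has volume $2\operatorname{vol}(Q)/R$, so the child is a shrink.

**Step 3: the size of the child.** In every case above, (2) shows that the first $d$ coordinates of a point of $B^*$ form a vector $u\in2\kappa^{11}M$. If a coordinate was appended, (7) shows that it is within $\kappa^{10}\nu^7$ of $\theta\cdot u$. So it takes $\lesssim1$ integer values for each $u$. Now (F1) gives $\#B^*[L']\lesssim\#M[L']$.

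**Step 4: if nothing was output, (A) holds.** This step is analysis only.

Let $\Lambda=\mathbb Z^m\cap\ker\pi$. This lattice is primitive, so every integral functional on it extends to some $\xi\in\mathbb Z^m$. No candidate was accepted, so (F4) gives vectors $v_1,\dots,v_{m-d}\in\Lambda\cap\nu^{-3}K$ that span $\ker\pi$. Write
$$v_l=\nu^{-3}\bigl(\phi(y^l)+z^l\bigr),\qquad y^l\in[-1,1]^J,\quad r(|y^l|)\le1,\quad\|z^l\|_\infty\le R^2,$$
where $|y^l|$ is taken coordinatewise.

For all $h$ and $k$, maximality of $D_h$ gives subsets $D^+,D^-\subseteq D_h$ with $a(D^+)-a(D^-)=b_k$. Thus $D_h$ can serve as a *switch* for $b_k$, with the two states $D^+$ and $D^-$. Summing these representations over all $h$ and applying (2) gives $Hb_k\in2\nu\kappa M$. With (6) and $2\nu^3\le R$, this yields
$$Q\subseteq R^{-5}M.\tag{8}$$

Let $S$ be optimal with $a(S)\in x+Q$. By (F6), choose $E\subseteq S\setminus J$ with $|E|<R$ and $a(E)\equiv a(S)\pmod\Gamma$. We will construct a set with sum $a(S)$ and cost at most $r(E)+4$. Optimality then gives $r(S\setminus E)\le4$. Together with (8), this proves (A) with $S^\circ=S\setminus E$.

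*Reserve switches.* Among the $D_h$ disjoint from $E$, assign $2R^3$ switches to each $b_k$, half in each state. Let $U$ be the union of $E$ and these sets $D_h$, so that $|U|\le R^4$. Let $U_0\subseteq U$ consist of $E$ and the chosen states.

Let $C^-$ be defined like $C$, but with $q$ vanishing on $U$. By (5) and (8),
$$x+M\subseteq C^-+(R^4+2)Q\subseteq C^-+M/4.$$
Comparing support functions gives $x+\frac34M\subseteq C^-$. The residual target $x'=a(S)-a(U_0)$ lies in $x+M/4$. Therefore
$$x'+M/2\subseteq C^-\subseteq x'+2\kappa M.$$

*Choose a fractional solution with room to move.* Put $q^*=\frac1{2m}\sum_l|y^l|\in[0,\frac12]^J$ and $\alpha=1/(5\kappa)$. Then $a(q^*)\in C^-$, so
$$x'-\tfrac{\alpha}{1-\alpha}\bigl(a(q^*)-x'\bigr)\in x'+M/2\subseteq C^-.$$
Mix a fractional solution for this point with $q^*$, using weights $1-\alpha$ and $\alpha$. The result $q$ vanishes on $U$ and satisfies
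$$a(q)=x',\qquad r(q)\le1,\qquad \alpha q_i^*\le q_i\le1-\alpha q_i^*\quad(i\in J).\tag{9}$$
Let $q_J$ be its restriction to $J$.

*Round outside $J$ and fix the residue.* Apply (F5) to $q$ on $I\setminus(J\cup U)$. This gives a set $T$ with $r(T)\le1$ and an error in $dQ$.

Consider the family consisting of the items of $T$ and the switches, where a switch contributes the sum of its current state. By (F6), we can drop fewer than $R$ members so that the rest sums to $0$ modulo $\Gamma$. Let $V$ consist of $E$, the remaining items of $T$, and the states of the remaining switches. Then
$$u:=a(S)-a(V)\in\Gamma,\qquad u-a(q_J)\in(d+\nu R)Q.$$
By (6), $u=\pi(\phi(q_J)+z)$ for a real vector $z$ with $\|z\|_\infty\le2\nu R^2$.

*Move to an integer point.* The fiber $\pi^{-1}(u)$ contains an integer point, and the integer vectors $v_l$ span $\ker\pi$. So there are $s_l\in[0,1]$ with
$$\zeta:=\phi(q_J)+z+\sum_ls_lv_l\in\mathbb Z^m.$$
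Put $q'=q_J+\nu^{-3}\sum_ls_ly^l$. Coordinatewise, $|q'-q_J|\le2m\nu^{-3}q^*\le\alpha q^*$. By (9), $q'\in[0,1]^J$ and $r(q')\le2$. Also $\|\zeta-\phi(q')\|_\infty\le3\nu R^2$.

*Round inside $J$ and repair.* Apply (F5) to $q'$ with the vectors $\phi_i$. This gives $T'\subseteq J$ with $r(T')\le2$. The integer vector $\zeta-\phi(T')$ has entries of absolute value at most $3\nu R^2+m\le R^3-R$.

Each $b_k$ still has at least $R^3-R$ switches in each state. We can therefore toggle switches to add exactly $\pi(\zeta-\phi(T'))=u-a(T')$. After toggling, $V\cup T'$ has sum $a(S)$. Its cost is at most $r(E)+1+2+R^4/H\le r(E)+4$, as required. ∎

## 6. Processing a node

### One cap per cell

Call a cell *live* if it meets the polytope
$$\{a(p):p\in[0,1]^I,\ c(p)\le1,\ \|w(a(p))-t\|_\infty\le L\}.$$
This polytope contains every relevant sum and lies in a translate of $2\cdot B[L]$. By (C), there are $\lesssim\#B[L]/\Psi$ live cells. The center $x$ of a live cell satisfies $x+Q\subseteq C_0(1)$, where $C_0(\cdot)$ is the set $C_\lambda(\cdot)$ for $\lambda=0$. So Lemma 4 applies at $x$.

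For each live cell, compute caps of heights $1,\frac12,\frac14,\dots$, and stop at the first one for which Lemma 7 gives outcome (B).

This search is short. Let $b\ge\nu$ bound the bit lengths of the working costs, their common denominator, and the zonotope's vertices. By Cramer's rule, any $d+1$ items satisfy a nonzero integer relation $\sum y_ia_i=0$ with $|y_i|\le d!\,\Psi\le 2^\nu$. By (P) and the form of the working costs,
$$\Bigl|\sum_i y_i\bar c_i\Bigr|=\Bigl|\sum_i y_ic_i\Bigr|\ge2^{-b}.$$
Once $\Delta<2^{-b-2\nu}$, at most $d$ items are cheap. Then $J$ is empty and the search stops.

In Lemma 4, $\lambda$ is an average of vertices of a polytope whose inequalities have bit length $\operatorname{poly}(d)\,b$. So $b$ grows by a factor $\operatorname{poly}(d)$ from parent to child. The depth is at most $2j+e$, so $b\lesssim1$, as claimed in Section 3.

The final cap of a cell $\kappa^5$-captures every relevant set with sum in that cell. At height $1$ this is Lemma 6. Otherwise the preceding cap had outcome (A), and Lemma 5 applies. In particular, we may discard every cell whose final cap violates $Q\subseteq\kappa^5M$, since it contains no relevant sum.

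### Selecting the children

Scan the remaining cells in order of nonincreasing cap height. Keep the cap at $x$ unless $x\in x'+M'$ for a previously kept cap $(\lambda',\Delta',M')$ at $x'$.

**Lemma 8 (packing).** Every relevant set is $\kappa^9$-captured by a kept cap. For every $L'\ge L$,
$$\sum_{\text{kept caps}}\#M[L']\lesssim\#B[L'].$$

*Proof.* The first claim follows from Lemma 5.

For the second, we show that the sets $x+\kappa^{-5}M$ of the kept caps are disjoint. Suppose two meet, and the one at $x'$ was kept before the one at $x$. Lemma 5 gives $M\subseteq\kappa^4M'$. Hence $x\in x'+\kappa^{-5}(1+\kappa^4)M'\subseteq x'+M'$, a contradiction.

Next apply Lemma 5 with $\lambda'=0$ and $\Delta'=1$. It gives
$$x+M\subseteq C_0(\kappa^2)\subseteq\kappa^2B+2Q\subseteq2^{\operatorname{poly}(d)}B.$$
Also $\|w(x)-t\|_\infty\le2^{\operatorname{poly}(d)}L$. So the disjoint sets $x+\kappa^{-5}\cdot M[L']$ all lie in one translate of $2^{\operatorname{poly}(d)}\cdot B[L']$. Their centers are integer points. Applying (F1) on both sides finishes the proof. ∎

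To implement the scan, let each kept cap mark the live centers in $x'+M'$. They are found by listing the cells that meet
$$\{y\in x'+M':\|w(y)-t\|_\infty\le L+\max_{u\in Q}\|w(u)\|_\infty\}.$$
By (C) and Lemma 8, the total marking time is $\lesssim\#B[L]$.

### Combining the answers

For each kept cap, work in the flipped coordinates of Section 5, and let $t^*$ be the correspondingly shifted window center. Recurse on the pool from Lemma 7(B), with center $t^*$ and radius $L^*=L+R^8W$. Put
$$X=\{y\in\kappa^{11}M:\|w(y)-t^*\|_\infty\le L^*\}.$$

Let $S$ be the flipped version of a relevant set that this cap $\kappa^9$-captures. Its witness satisfies $r(S^\circ)\le\kappa^9$ and $|S\setminus S^\circ|<R$. We need three facts.

1. **$|S\setminus J|\le R^8$.** At most $\kappa^9H$ items of $S^\circ$ are not cheap, and the sets $D_h$ contain at most $\nu H$ items. Finally, $R+\kappa^9H+\nu H\le R^8$.

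2. **$S\cap J$ is relevant in the child.** We have $r(S\cap J)\le\kappa^9+R/H\le\kappa^{10}$. Its sum lies in the child's window by fact 1. A cheaper subset of $J$ with the same sum in the child would improve $S$.

3. **If $S\cap J\subseteq S'\subseteq S$, then $a(S')\in X$.** By (2), $a(S'\cap S^\circ)\in2\kappa^{10}M$. By the definition of capturing, $a(S'\setminus S^\circ)\in\kappa^9M$. The window condition follows from fact 1.

Since $S$ is optimal, it uses the cheapest items within each run of $I\setminus J$. List the $R^8$ cheapest items of every such run, and number them $1,\dots,n'$. Here $n'\lesssim R^8\Psi$. By fact 1, the list contains $S\setminus J$.

We insert these items by color coding [AYZ95, Bri17]. The product of the pairwise differences of the indices of $S\setminus J$ has at most $R^{16}\log_2n'$ prime factors. So for one of the first $R^{16}\lceil\log_2n'\rceil+1$ primes, these indices have distinct residues. For each of these primes, do the following.

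- Start from the child's table, mapped back to $\mathbb Z^d$ and restricted to $X$. Keep the minimum when entries collide.
- Process the residue classes of the list in turn. For a class, form the table on $Q$ holding the least true cost of a class item with each vector, and $0$ at the origin. Take its min-plus convolution with the current table, and restrict the result to $X$.

Finally, undo the flip and return the entrywise minimum over all primes and all kept caps.

Every entry comes from a set of distinct items. For a relevant $S$, Lemma 8 supplies a capturing cap. By fact 2 and induction, the child has an entry at least as good as $S\cap J$. By fact 3, a separating prime extends that entry by $S\setminus J$ without leaving $X$. So the returned table is correct.

## 7. Running time

We perform each convolution cell by cell. The part of the current table in one cell, and the table on $Q$, are encoded as ordinary arrays using the mixed radices $4n_k+1$. No carries occur, so one min-plus convolution of length at most $2^d\Psi$ suffices. True costs have $O(G)$ bits, and missing entries are replaced by a larger $O(G)$-bit number.

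By (1), $2^d\Psi=O(W^e)$. Splitting each call into $O(1)$ calls makes all lengths at most $W^e$. We charge $\ell^\rho$ for a call of length $\ell$.

For one kept cap there are $\lesssim R^{32}$ residue classes over all primes. By (C), $X$ meets $\lesssim\#M[L^*]/\Psi$ cells. Finding the caps costs $\lesssim R^7\Psi$ per live cell. Reading a child's table is charged to the child. By Lemma 8, the work and charges at a node total
$$\lesssim R^{32}\,\#B[L^*]\,\Psi^{\rho-1}.\tag{10}$$

Fix a level $j$. The nodes of level at most $j$ form a tree of depth at most $2j+e$. All their radii $L$ and $L^*$ are at most
$$\bar L=(2j+e+2)(2R_j)^8W.$$
By Lemmas 7 and 8, at each of these nodes
$$\sum_{\text{children}}\#B^*[\bar L]\lesssim\#B[\bar L].$$
At the root $w$ is injective, so $\#B[\bar L]\le(2\bar L+1)^e$. A product of $2j+e$ factors $G^{\operatorname{poly}(j)}$ is again $G^{\operatorname{poly}(j)}$. Therefore
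$$\sum_{\text{nodes of level }j}\#B[\bar L]\le G^{\operatorname{poly}(j)}R_j^{8e}W^e.$$

Combine this with (10) and (1), and recall that $(\rho-1)/\eta=33+8e$. The total cost of level $j$ is at most
$$G^{\operatorname{poly}(j)}\,R_j^{32+8e}\,W^{e\rho}\,(R_0/R_j)^{33+8e}
=W^{e\rho}\,R_0^{33+8e}\,G^{\operatorname{poly}(j)-C_0(1+\eta)^j}.$$
The last exponent is bounded above by a constant independent of $j$. Also $R_0=\operatorname{poly}(G)$, and there are $O(\log G)$ levels. So all work and charges after the $\widetilde O(N)$ preprocessing total $\widetilde O(W^{e\rho})$.

To recover a solution, keep all tables and backtrack from the requested entry, scanning one residue class at each convolution step. This follows one path down the recursion. Adding the signed counts of its anchors and inserted items gives the number of copies of each column. We distribute these copies among the records in order of cost. This fits in the same time bound and proves Theorem 1. ∎
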